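# Simultaneous uniformization of $G$-bundles on smooth and singular irreducible curves

Claude

*Autonomous unpublished manuscript*

## Introduction

A basic question about $G$-bundles on curves is how the bundles on two different curves are related, in particular when a smooth curve $Y$ specializes to a singular curve $X$. The algebraic approach is to construct a flat limit of the moduli spaces. This was done for $\mathrm{Sp}(r)$ and $\mathrm{O}(r)$ in [Fa3]. For $\mathrm{SL}(r)$ and irreducible $X$, Sun [Su] identified the support of the limit with the locus proposed in [NS]. Later constructions are in [So], [BG], [Wil] and [ZZ]. They all compare the two curves only in the limit.

In this paper we study a direct, transcendental relation. A representation of $\pi_1(X)$ defines a holomorphic bundle on $Y$, and its conjugate defines one on the normalization of $X$. We show that these two bundles can be prescribed independently of each other, in explicit Zariski dense open subsets of the moduli spaces.

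We work over $\mathbb C$. Let $G$ be a simply connected semisimple group, $K$ a maximal compact subgroup, and $g\mapsto\bar g$ the conjugation of $G$ fixing $K$. For a smooth projective curve $C$ of genus at least $2$, let $\mathcal U_C$ be the moduli space of semistable $G$-bundles. Let $E_C(\rho)$ be the holomorphic $G$-bundle defined by $\rho:\pi_1(C)\to G$. A stable bundle $E$ is *very stable* if $H^0(C,\mathrm{ad}\,E\otimes\omega_C)$ has no nonzero nilpotent element. Such bundles form a dense Zariski open subset of $\mathcal U_C$ (see [La], [Fa2], [Gi]).

Let $X$ be an irreducible projective curve whose only singularities are $\delta\ge0$ nodes, and let $\pi:\widetilde X\to X$ be its normalization. A *collapsing map* from a smooth projective curve $Y$ is a continuous map $q:Y\to X$ which contracts $\delta$ disjoint circles to the nodes and is an orientation preserving homeomorphism elsewhere. A specialization gives such a map, but we do not assume that $Y$ is close to $X$.

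**Theorem 1.** *Let $q:Y\to X$ be a collapsing map, and assume that $\widetilde X$ has genus at least $2$. For any very stable $G$-bundles $E$ on $Y$ and $F$ on $\widetilde X$, there is a representation $\rho:\pi_1(X)\to G$ such that*
$$E_Y(q^*\rho)\cong E,\qquad E_{\widetilde X}(\pi^*\bar\rho)\cong F .$$
*In particular (the case $\delta=0$), given two complex structures of opposite orientations on a closed surface of genus at least $2$, and a very stable $G$-bundle for each, there is one flat $G$-bundle which induces both.*

The last statement is an analogue for bundles of the simultaneous uniformization theorem of Bers [Be]. When $Y=X$, $q=\mathrm{id}$ and $E=F$, a solution is the unitary representation given by Narasimhan–Seshadri and Ramanathan ([NaS], [Ra]).

The proof uses the three-manifold bounded by $Y$ and $\widetilde X$, and it applies to other three-manifolds. Call a subset of an $n$-dimensional variety *thin* if it is covered by countably many holomorphic images of complex manifolds of dimension less than $n$.

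**Theorem 2.** *Let $N$ be a compact connected orientable three-manifold with $H_2(N,\mathbb Q)=0$, whose boundary is connected of genus at least $2$. Let $C$ be the boundary with any complex structure. Then every point of $\mathcal U_C$ outside a thin subset is induced by a representation $\pi_1(N)\to G$.*

For example, $N$ may be the exterior of any connected graph in $S^3$ with first Betti number at least $2$, however it is knotted.

The closest earlier results that we know concern free groups. Florentino [Fl] proved that the map from Schottky representations to bundles is a local isomorphism at irreducible unitary points, and asked about its image; see [CFF] for general $G$. Our Lemma 3.1 is his argument. Faltings [Fa1] proved a global theorem for vector bundles on Mumford curves. Baba [Ba] recovered the theorem of Bers by intersecting two holonomy varieties, which is the point of view taken here.

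We use the Wess–Zumino–Witten action [Wi]. As a function of the metric it is Donaldson's functional [Do]. Its use as a generating function for holomorphic connections follows [MT]. The new point is Proposition 2.5: over compact sets of very stable bundles, the action grows quadratically with the distance from the unitary connection. We deduce this from the boundedness of the Borel class [BBI], by straightening simplices as in [Gr].

Our results stop short of all stable bundles, since Proposition 2.5 needs the absence of nilpotent Higgs fields. We do not know whether Theorem 1 holds for every stable pair, and we make no claim about uniqueness of $\rho$.

The action is introduced in Section 1 and estimated in Section 2. Both theorems are proved in Section 3.

## §1 The action of a flat bundle

Fix an embedding $G\subset\mathrm{SL}(r)$ with $K=G\cap\mathrm{SU}(r)$, so that $\bar g=(g^\dagger)^{-1}$. Let $N$ be a compact connected oriented three-manifold. Assume that its boundary $C=C_1\sqcup\dots\sqcup C_l$ is nonempty, that each $C_j$ has genus at least $2$, and that $C$ has a complex structure inducing the boundary orientation. Put
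$$\mathcal U=\prod_j\mathcal U_{C_j},\qquad n=\dim\mathcal U .$$
A bundle on $C$ is called stable, or very stable, if it is so on each component. For a one-form $\alpha$ on $C$, we write $\alpha'$ and $\alpha''$ for its parts of type $(1,0)$ and $(0,1)$.

Let $\nabla$ be a flat $\mathrm{SL}(r)$-connection on $N$. A *metric* will always mean a smooth hermitian metric of determinant one. In a flat frame it is a positive hermitian matrix $H$, and
$$\omega=H^{-1}dH$$
is a globally defined, self-adjoint, endomorphism valued one-form. It satisfies $d\omega=-\omega\wedge\omega$. On $C$, the Chern connection of $H$ for the holomorphic structure $\nabla''$ is $\nabla+\omega'$. Its curvature is $F_H=\bar\partial\omega'$. We put
$$\theta=-\omega',\qquad \|\theta\|_H^2=i\int_C\operatorname{tr}(\theta\wedge\theta^*)=i\int_C\operatorname{tr}(\omega'\wedge\omega'').$$
Thus $\nabla|_C$ is the Chern connection plus $\theta$.

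**Definition 1.1.** The *Wess–Zumino term* and the *action* are the real numbers
$$B(\nabla,H)=\frac i3\int_N\operatorname{tr}(\omega^3),\qquad S(\nabla,H)=\|\theta\|_H^2-B(\nabla,H).$$

**Lemma 1.2.** *Fix $\nabla$, let $H$ vary, and put $\xi=H^{-1}\dot H$. Then*
$$\dot B=i\int_C\operatorname{tr}(\xi\,\omega^2),\qquad \dot S=2i\int_C\operatorname{tr}(\xi F_H).$$
*In particular, $B$ and $S$ depend on $H$ only through $H|_C$.*

*Proof.* We have $\dot\omega=d\xi+[\omega,\xi]$, and the commutator contributes nothing to either trace. Since $d(\omega^2)=0$, the derivative of $\frac13\operatorname{tr}(\omega^3)$ is $d\operatorname{tr}(\xi\omega^2)$. This gives the first formula. The derivative of $\|\theta\|_H^2$ is
$$i\int_C\operatorname{tr}(\partial\xi\wedge\omega''+\omega'\wedge\bar\partial\xi)=i\int_C\operatorname{tr}\big(\xi(\bar\partial\omega'-\partial\omega'')\big)=i\int_C\operatorname{tr}\big(\xi(2F_H+\omega^2)\big),$$
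where we used $\bar\partial\omega'+\partial\omega''=-\omega^2$. Finally, two metrics with the same boundary values are joined by the pointwise geodesic, along which $\xi|_C=0$. ∎

Every metric on $C$ extends to $N$. We may therefore write $B(\nabla,k)$ and $S(\nabla,k)$ for a metric $k$ given only on $C$.

**Lemma 1.3.** *Fix the smooth bundle and $H$, let $\nabla$ vary among flat connections, and put $\alpha=\dot\nabla$. Then*
$$\dot S=4\operatorname{Re}\Big(i\int_C\operatorname{tr}(\theta\wedge\alpha'')\Big).$$

*Proof.* If $\nabla=d+A$ in some frame, then $\omega=H^{-1}dH-A-A^*$, the adjoint being taken for $H$. So $\dot\omega=-\alpha-\alpha^*$. The form $\alpha$ is $\nabla$-closed, hence $d\operatorname{tr}(\alpha\wedge\omega)=\operatorname{tr}(\alpha\wedge\omega^2)$. It follows that
$$-\dot B=2\operatorname{Re}\Big(i\int_N\operatorname{tr}(\alpha\wedge\omega^2)\Big)=2\operatorname{Re}\Big(i\int_C\operatorname{tr}(\alpha'\wedge\omega''+\alpha''\wedge\omega')\Big).$$
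The derivative of $\|\theta\|^2_H$ is
$$-2\operatorname{Re}\Big(i\int_C\operatorname{tr}(\alpha'\wedge\omega''+\omega'\wedge\alpha'')\Big).$$
Adding the two expressions proves the lemma. ∎

We recall some standard facts (see [Ra], [Fa2]). The variety $\mathcal U$ is irreducible, and it is homeomorphic to $\prod_j\operatorname{Hom}(\pi_1(C_j),K)/K$. A stable bundle has a unique reduction to $K$ with flat Chern connection, and this reduction depends smoothly on parameters.

The stable bundles whose automorphism group on each $C_j$ is the centre of $G$ form a smooth dense Zariski open subset $\mathcal U^{rs}\subset \mathcal U$. Its tangent space at $E$ is $H^1(C,\mathrm{ad}\,E)$. We give this space the norm induced by the $L^2$-norm on $(0,1)$-forms.

**Definition 1.4.** Let $\rho:\pi_1(N)\to G$ be a representation, with flat connection $\nabla$, which induces a stable bundle $E_C(\rho)$ on $C$. Let $h$ be the metric on $C$ given by its flat $K$-reduction. We set
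$$S(\rho)=S(\nabla,h),\qquad T(\rho)=\|\theta\|_h .$$

Here $\theta$ is the difference of two flat $G$-connections with the same $(0,1)$-part. So $\theta\in H^0(C,\mathrm{ad}\,E_C(\rho)\otimes\omega_C)$.

**Lemma 1.5.** *Let $\rho_t$ be a smooth path of representations such that $\gamma(t)=E_C(\rho_t)$ lies in $\mathcal U^{rs}$. Then*
$$\Big|\frac d{dt}S(\rho_t)\Big|\le4\,T(\rho_t)\,\|\dot\gamma(t)\| .$$

*Proof.* Locally in $t$, realize $\rho_t$ by a smooth family of flat connections on a fixed bundle. Since $F_h=0$, Lemma 1.2 shows that the variation of $h$ contributes nothing. By Lemma 1.3, the derivative is the pairing of $\theta$ with $\alpha''$. As $\theta$ is holomorphic, this pairing depends only on the Dolbeault class of $\alpha''$, which is $\dot\gamma$. Now apply the Cauchy–Schwarz inequality. ∎

## §2 An estimate for the Wess–Zumino term

Let $\mathcal H$ be the symmetric space of positive hermitian $r\times r$ matrices of determinant one. It carries the closed $\mathrm{SL}(r)$-invariant real three-form
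$$\beta=\frac i3\operatorname{tr}\big((H^{-1}dH)^3\big).$$
A metric on a flat bundle is an equivariant map from the universal cover of $N$ to $\mathcal H$, and $B$ is the integral over $N$ of the pullback of $\beta$. By a *flat* we mean a translate of the set of diagonal matrices in $\mathcal H$. Flats are totally geodesic, and $\beta$ vanishes on them.

We use the following theorem of Bucher, Burger and Iozzi [BBI], which builds on a cocycle of Goncharov: *the comparison map*
$$H^3_{cb}(\mathrm{SL}(r,\mathbb C),\mathbb R)\longrightarrow H^3_c(\mathrm{SL}(r,\mathbb C),\mathbb R)$$
*from continuous bounded cohomology to continuous cohomology is an isomorphism.* Only its surjectivity is needed.

**Lemma 2.1.** *There are a constant $c_0$ and an $\mathrm{SL}(r)$-invariant real function $e$ on the space of $C^1$-maps $\Delta^2\to\mathcal H$ such that*

1. *$e$ is continuous in the $C^1$-topology;*
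2. *$e(f)=0$ if the image of $f$ lies in a flat;*
3. *for every smooth $f:\Delta^3\to\mathcal H$ we have $\big|\int_f\beta-e(\partial f)\big|\le c_0$.*

*Proof.* For $y_0,\dots,y_j\in\mathcal H$, let $[y_0,\dots,y_j]:\Delta^j\to\mathcal H$ send $(t_i)$ to the point minimizing $\sum t_i\,d(y_i,\cdot)^2$. Since $\mathcal H$ is simply connected and nonpositively curved, this point is unique and depends smoothly on $(t_i,y_i)$. The construction commutes with isometries and with taking faces. If the vertices lie in a flat, so does the simplex.

By Stokes' theorem,
$$v(y_0,\dots,y_3)=\int_{[y_0,\dots,y_3]}\beta$$
is a continuous invariant cocycle. The theorem quoted above gives
$$v=c+\delta b,$$
with $b$ and $c$ continuous and invariant, and $c$ bounded. These are at first functions on powers of the group. Averaging each variable over $\mathrm{SU}(r)$ makes them functions on $\mathcal H^3$ and $\mathcal H^4$.

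Entrywise complex conjugation $\sigma$ is an isometry of $\mathcal H$ which normalizes the action of $\mathrm{SL}(r)$. It satisfies $\sigma^*\beta=-\beta$, hence $\sigma^*v=-v$. So we may replace $b$ and $c$ by $\frac12(b-\sigma^*b)$ and $\frac12(c-\sigma^*c)$. Then $b$ vanishes on triples of diagonal matrices, and by invariance on all triples lying in a flat.

For a singular simplex $f$, let $s(f)$ be the simplex constructed above with the same vertices. Let $P(f)$ be the prism given by the geodesic homotopy from $s(f)$ to $f$, so that $\partial P+P\partial=\mathrm{id}-s$. For a triangle $f$ with vertices $y_0,y_1,y_2$, define
$$e(f)=b(y_0,y_1,y_2)+\int_{P(f)}\beta .$$
Properties (1) and (2) follow from the construction. For a three-simplex $f$ with vertices $y_0,\dots,y_3$, we have
$$\int_f\beta=v(y_0,\dots,y_3)+\int_{P(\partial f)}\beta=c(y_0,\dots,y_3)+e(\partial f),$$
which proves (3). ∎

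Fix a conformal metric on $C$. The *norm* of a singular chain is the sum of the absolute values of its coefficients.

**Lemma 2.2.** *There is a constant $c_1$ with the following property. For every power $m$ of $2$, there is a smooth singular chain $Z_m$ representing the fundamental class of $(N,C)$ such that*

1. *$Z_m$ and $\partial Z_m$ have norm at most $c_1m^2$;*
2. *the triangles of $\partial Z_m$ have first derivatives bounded by $c_1/m$ and second derivatives bounded by $c_1/m^2$.*

*Proof.* Let $Z_1$ come from a smooth triangulation of $N$. Write $x_{ij}$ for the midpoint of $x_i$ and $x_j$. Define a subdivision operator on singular chains of dimension at most $2$ by the affine formulas
$$\mathrm{sd}[x_0,x_1]=[x_0,x_{01}]+[x_{01},x_1],$$
$$\mathrm{sd}[x_0,x_1,x_2]=[x_0,x_{01},x_{02}]+[x_{01},x_1,x_{12}]+[x_{02},x_{12},x_2]-[x_{01},x_{02},x_{12}].$$
This is a natural chain map. By acyclic models, there is a natural homotopy $D$, given by fixed affine chains, with $\partial D+D\partial=\mathrm{sd}-\mathrm{id}$. Put
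$$Z_{2m}=Z_m+D\,\partial Z_m .$$
Then $\partial Z_{2m}=\mathrm{sd}\,\partial Z_m$, and the added chain lies in $C$. The norm of $\partial Z_m$ is $O(m^2)$. Summing a geometric series gives the same bound for $Z_m$. Each triangle of $\partial Z_m$ is a triangle of $\partial Z_1$ composed with an affine map whose image has diameter $O(1/m)$. This gives (2). ∎

For a matrix valued $(1,0)$-form $\phi$ on $C$, let $\psi$ denote its coefficient at a point with respect to a unit covector. For a metric $k$, the norms $|\psi|_k$ and $|[\psi,\psi^*]|_k$ do not depend on the covector. Here the adjoint is taken for $k$.

**Lemma 2.3.** *For all $M,\varepsilon>0$ there is an $\eta>0$ with the following property. Let $k$ be a metric on the trivial bundle over $C$, and let $\phi$ be a continuous $(1,0)$-form satisfying*
$$|\psi|_k\le M,\qquad |[\psi,\psi^*]|_k\le\eta$$
*everywhere. Let $\nabla_\nu$ be flat $\mathrm{SL}(r)$-connections on $N$ whose restrictions to $C$ are identified with $d+A_\nu$. Assume that $A_\nu/T_\nu\to\phi$ uniformly, for some numbers $T_\nu\to\infty$. Then*
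$$\limsup_\nu\ T_\nu^{-2}\,|B(\nabla_\nu,k)|\le\varepsilon .$$

*Proof.* After a gauge transformation independent of $\nu$, we can assume that $k$ is the standard metric. Choose $R$ with
$$c_1(c_0+1)R^{-2}\le\varepsilon .$$
Let $\psi$ be a trace free matrix with $|\psi|\le M$. Let $\ell:\Delta^2\to\mathbb C$ be a real affine function which vanishes at the first vertex and has $|d\ell|\le2c_1R$. Consider the triangle
$$f_{\psi,\ell}=\exp(-\ell\psi)^\dagger\exp(-\ell\psi):\ \Delta^2\longrightarrow\mathcal H .$$
These triangles form a compact family. If $\psi$ is normal, it is diagonal in a unitary basis, so $f_{\psi,\ell}$ lies in a flat and $e(f_{\psi,\ell})=0$. By compactness there is an $\eta>0$ such that
$$|e(f_{\psi,\ell})|\le\tfrac12\qquad\text{whenever }\ |[\psi,\psi^\dagger]|\le\eta. \tag{2.1}$$

For large $\nu$, let $m$ be the power of $2$ with $R\le T_\nu/m<2R$. Let $\tau$ be a triangle of $\partial Z_m$. Lemma 2.2 (2) and the uniform continuity of $\phi$ give
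$$\tau^*A_\nu=\psi\,d\ell+o(1),$$
where $\psi$ is the coefficient of $\phi$ at the first vertex and $\ell$ is as above. The error is uniform on $\Delta^2$ and uniform in $\tau$.

Let $\Phi$ be the flat frame over $\tau$ which is the identity at the first vertex. It solves $d\Phi=-(\tau^*A_\nu)\Phi$. By Gronwall's inequality and this equation, $\Phi=\exp(-\ell\psi)+o(1)$ in the $C^1$-norm. In this frame the metric is the triangle
$$\Phi^\dagger\Phi=f_{\psi,\ell}+o(1).$$
Since $e$ is continuous and the family in (2.1) is compact, we get $|e(\Phi^\dagger\Phi)|\le1$ for all $\tau$, once $\nu$ is large.

Now extend $k$ to $N$, and apply Lemma 2.1 (3) to each simplex of $Z_m$, using a flat frame over it. As $e$ is invariant, its value on a face does not depend on the frame. So the face terms add up to the value of $e$ on $\partial Z_m$. Hence
$$|B(\nabla_\nu,k)|\le c_0c_1m^2+c_1m^2\le c_1(c_0+1)R^{-2}T_\nu^2\le\varepsilon T_\nu^2 .$$
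∎

The next lemma is an application of the convexity of Kempf and Ness [KN].

**Lemma 2.4.** *Let $\phi$ be a smooth matrix valued $(1,0)$-form on $C$, let $h$ be a metric, and let $\eta>0$. Then there is a metric $k$ with $|\psi|_k\le|\psi|_h$ and $|[\psi,\psi^*]|_k\le\eta$ everywhere.*

*Proof.* Fix a point of $C$. Along a geodesic of $\mathcal H$, the function $k\mapsto|\psi|_k^2$ is a sum of exponentials with nonnegative coefficients, so it is convex. For the Riemannian metric $\operatorname{tr}((k^{-1}dk)^2)$, its gradient has norm $|[\psi,\psi^*]|_k$.

For $\lambda>0$, let $k$ minimize
$$|\psi|_k^2+\lambda^2d(k,h)^2 .$$
This function is proper and has positive definite Hessian. So $k$ is unique and depends smoothly on the point of $C$. Comparison with the value at $h$ gives $|\psi|_k\le|\psi|_h$ and $\lambda\,d(k,h)\le|\psi|_h$. The vanishing of the gradient gives
$$|[\psi,\psi^*]|_k=2\lambda^2d(k,h)\le2\lambda|\psi|_h .$$
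It remains to take $\lambda$ small. ∎

**Proposition 2.5.** *Let $Q\subset\mathcal U$ be a compact set of very stable bundles. There are $a,T_0>0$ such that*
$$S(\rho)\ge a\,T(\rho)^2$$
*for all $\rho:\pi_1(N)\to G$ with $E_C(\rho)\in Q$ and $T(\rho)\ge T_0$.*

*Proof.* Let $\rho_\nu$ be a sequence with $E_C(\rho_\nu)\in Q$ and $T_\nu=T(\rho_\nu)\to\infty$. It is enough to find a subsequence along which $\liminf S(\rho_\nu)/T_\nu^2>0$.

Trivialize the $K$-reductions on $C$, so that $h$ is the standard metric and
$$\nabla_\nu|_C=D_\nu+\theta_\nu$$
with $D_\nu$ a flat $K$-connection. The space $\operatorname{Hom}(\pi_1(C_j),K)$ is compact. After passing to a subsequence and changing the trivializations, we can thus assume that $D_\nu\to D$ in $C^\infty$. The bundle $E$ defined by $D$ lies in $Q$.

The forms $\theta_\nu/T_\nu$ are holomorphic for $D_\nu''$ and have norm one. By elliptic estimates, a further subsequence converges in $C^\infty$ to some
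$$0\ne\phi\in H^0(C,\mathrm{ad}\,E\otimes\omega_C).$$
Since $E$ is very stable, $\phi$ is not nilpotent. So its eigenvalues $\lambda_1,\dots,\lambda_r$, which are $(1,0)$-covectors at each point, satisfy
$$\mu:=i\int_C\sum_j\lambda_j\wedge\bar\lambda_j>0 .$$

Take $M=\sup|\psi|_h$ and $\varepsilon=\mu/2$ in Lemma 2.3. For the resulting $\eta$, choose $k$ by Lemma 2.4. Then
$$\limsup\ T_\nu^{-2}\,|B(\nabla_\nu,k)|\le\mu/2. \tag{2.2}$$

The holomorphic structures $\nabla_\nu''=D_\nu''$ converge in $C^\infty$, and $k$ is independent of $\nu$. This has two consequences. First, the Chern connections of $h$ and $k$ differ by a form which is bounded independently of $\nu$. So the first term of $S(\nabla_\nu,k)$ is
$$T_\nu^2\big(\|\phi\|_k^2+o(1)\big)\ge T_\nu^2\big(\mu+o(1)\big). \tag{2.3}$$
Here we used Schur's inequality: the squared norm of a matrix is at least the sum of the squared absolute values of its eigenvalues.

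Second, along a fixed path of metrics from $h$ to $k$, the Chern curvatures are bounded independently of $\nu$. So Lemma 1.2 gives
$$S(\rho_\nu)=S(\nabla_\nu,k)+O(1). \tag{2.4}$$
From (2.2), (2.3) and (2.4) we obtain $\liminf S(\rho_\nu)/T_\nu^2\ge\mu/2$. ∎

## §3 Representations with prescribed bundles

Let
$$\mathcal X=\prod_j\operatorname{Hom}(\pi_1(C_j),G)/\!/G .$$
A representation inducing a stable bundle is irreducible, because a flat parabolic reduction has degree zero. It is therefore determined up to conjugation by its point in the character variety. These points form an open subset $\mathcal X^s\subset\mathcal X$ in the classical topology, and we have a holomorphic map
$$V:\mathcal X^s\longrightarrow\mathcal U,\qquad \rho\longmapsto E_C(\rho).$$

Call $\rho_0:\pi_1(N)\to K$ *good* if the image of every $\pi_1(C_j)$ is dense in $K$. Then $E_0=E_C(\rho_0)$ lies in $\mathcal U^{rs}$. The differential of $V$ at $\rho_0|_C$ is the natural map
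$$H^1(C,\mathrm{ad}\,\rho_0)\longrightarrow H^1(C,\mathrm{ad}\,E_0) \tag{3.1}$$
from the cohomology of the local system to coherent cohomology. The source has a real structure, given by the Lie algebra of $K$.

**Lemma 3.1.** *Let $\rho_0$ be good. Let $W\subset H^1(C,\mathrm{ad}\,\rho_0)$ be a complex subspace which is stable under conjugation and consists of classes extending to $N$. Then (3.1) is injective on $W$.*

*Proof.* A class in the kernel is represented by a holomorphic one-form $\alpha$. If the class lies in $W$, then so does the class of $\alpha^*$. Both extend to $N$, so Stokes' theorem gives $\int_C\operatorname{tr}(\alpha\wedge\alpha^*)=0$. Hence $\alpha=0$. ∎

Let $\mathcal U^0\subset\mathcal U^{rs}$ be the set of very stable points. It is a connected complex manifold, dense in $\mathcal U$.

**Lemma 3.2.** *Let $E$ be very stable, let $O\subset\mathcal U^0$ be a nonempty open set, and let $\Theta\subset\mathcal U$ be thin. There is a smooth path $\gamma:[0,1)\to\mathcal U^0\smallsetminus\Theta$ of finite length, with $\gamma(0)\in O$ and $\gamma(t)\to E$ as $t\to1$.*

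*Proof.* Near the unitary representation of $E$, the space $\prod_j\operatorname{Hom}(\pi_1(C_j),K)$ is a real analytic manifold. Its map to $\mathcal U$ is real analytic and open there. So the inverse image of $\mathcal U\smallsetminus\mathcal U^0$ is a nowhere dense analytic subset. A general short segment ending at the representation of $E$ meets it at most in the end point.

This segment comes from a smooth family of flat $K$-connections on a closed interval, so its image has finite length. Since $\mathcal U^0$ is connected, we obtain a path $\gamma_0$ with all the required properties, except that it may meet $\Theta$.

Trivialize the tangent bundle along $\gamma_0$, and put
$$\gamma_s(t)=\exp_{\gamma_0(t)}(\epsilon(t)s)$$
for $s$ in the unit ball of $\mathbb R^{2n}$. If the positive function $\epsilon$ and its derivative are small and decrease fast enough, these paths keep the properties of $\gamma_0$. The map $(t,s)\mapsto\gamma_s(t)$ is a submersion, and $\Theta$ has Hausdorff dimension at most $2n-2$. So the inverse image of $\Theta$ has Hausdorff dimension at most $2n-1$, and almost every $\gamma_s$ avoids $\Theta$. ∎

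**Theorem 3.3.** *Let $Z\subset\operatorname{Hom}(\pi_1(N),G)$ be a smooth locally closed subvariety containing a good representation $\rho_0$. Assume that the image $W$ of $T_{\rho_0}Z$ in $H^1(C,\mathrm{ad}\,\rho_0)$ is stable under conjugation and has dimension at least $n$. Then*

1. *every very stable bundle on $C$ is induced by a point in the Zariski closure of the image of $Z$ in $\mathcal X$;*
2. *every point of $\mathcal U$ outside a thin subset is induced by a point of $Z$.*

*Proof.* By Lemma 3.1, $W$ maps isomorphically onto $T_{E_0}\mathcal U$. Cutting $Z$ by general hyperplanes through $\rho_0$ and shrinking it, we can assume that $Z$ is irreducible of dimension $n$, and that $\rho\mapsto E_C(\rho)$ is a local isomorphism at $\rho_0$.

Let $\mathcal L\subset\mathcal X$ be the closure of the image of $Z$. It has dimension $n$. Choose a smooth dense Zariski open subset $\mathcal L^0\subset\mathcal L$ over which $Z$ is finite and étale. Define
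$$\mathcal L^1=\{x\in\mathcal L^0\cap\mathcal X^s\mid V(x)\in\mathcal U^0,\ \ V|_{\mathcal L^0}\text{ is a local isomorphism at }x\},$$
$$\Theta=(\mathcal U\smallsetminus\mathcal U^0)\ \cup\ V\big((\mathcal L\cap\mathcal X^s)\smallsetminus\mathcal L^1\big).$$
The set $\mathcal L^1$ is nonempty and open in $\mathcal L$. The set $\Theta$ is thin. Indeed, $\mathcal L\smallsetminus\mathcal L^0$ has dimension less than $n$, and the critical values of a holomorphic map form a thin set by stratification and the rank theorem.

Let $E$ be very stable. Apply Lemma 3.2 with $O=V(\mathcal L^1)$, and put $\gamma(1)=E$. Then $Q=\gamma([0,1])$ is a compact set of very stable bundles. Choose a point of $\mathcal L^1$ over $\gamma(0)$, and let $x_t$ be the lift of $\gamma$ to $\mathcal L^1$ starting there, on its maximal interval $[0,t_0)$. Since $Z$ is finite étale over $\mathcal L^0$, this path lifts further to a path $\rho_t$ in $Z$.

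Proposition 2.5 gives
$$T(\rho_t)^2\le T_0^2+|S(\rho_t)|/a. \tag{3.2}$$
Combining this with Lemma 1.5, we get
$$\Big|\frac d{dt}S(\rho_t)\Big|\le4\big(T_0^2+|S(\rho_t)|/a\big)^{1/2}\,\|\dot\gamma(t)\| .$$
As $\gamma$ has finite length, $S(\rho_t)$ is bounded on $[0,t_0)$. By (3.2), so is $T(\rho_t)$.

On $C$, the connection of $\rho_t$ is therefore a flat $K$-connection plus a holomorphic form of bounded norm. As in the proof of Proposition 2.5, along a sequence $t\to t_0$ these connections converge, up to gauge, to a flat connection inducing $\gamma(t_0)$. Since $\mathcal L$ is closed, we obtain a limit point
$$x\in\mathcal L\cap\mathcal X^s,\qquad V(x)=\gamma(t_0).$$

If $t_0<1$, then $\gamma(t_0)\notin\Theta$, so $x\in\mathcal L^1$. The local inverse of $V$ at $x$ then extends the lift beyond $t_0$, contradicting maximality. Thus $t_0=1$ and $V(x)=E$, which proves (1). If moreover $E\notin\Theta$, then $x\in\mathcal L^0$, so $x$ comes from $Z$. This proves (2). ∎

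We now deduce Theorem 1 and Theorem 2.

**Theorem 3.4.** *Let $q:Y\to X$ be a collapsing map, and assume that $\widetilde X$ has genus $\tilde g\ge2$. For any very stable $G$-bundles $E$ on $Y$ and $F$ on $\widetilde X$, there is a $\rho:\pi_1(X)\to G$ with $E_Y(q^*\rho)\cong E$ and $E_{\widetilde X}(\pi^*\bar\rho)\cong F$.*

*Proof.* Let $N$ be obtained from $Y\times[0,1]$ by attaching two-handles along the $\delta$ contracted circles in $Y\times\{0\}$. Then
$$\pi_1(N)=\pi_1(X)=:\Gamma,\qquad \partial N=Y\sqcup\widetilde X^-,$$
where $\widetilde X^-$ is $\widetilde X$ with the conjugate complex structure. The inclusions of the boundary components induce $q_*$ and $\pi_*$. The map $q_*$ is surjective, and $\Gamma$ is the free product of $\pi_1(\widetilde X)$ with a free group of rank $\delta$.

The group $\pi_1(\widetilde X)$ has a free quotient of rank two, and $K$ has a dense subgroup with two generators. So there is a $\rho_0:\Gamma\to K$ such that $\rho_0(\pi_1(\widetilde X))$ is dense. It is good. The variety
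$$\operatorname{Hom}(\Gamma,G)=\operatorname{Hom}(\pi_1(\widetilde X),G)\times G^\delta$$
is smooth at $\rho_0$, and its tangent space consists of all cocycles. Since $Y$ has genus $\tilde g+\delta$, we have
$$\dim H^1(\Gamma,\mathrm{ad}\,\rho_0)=(2\tilde g-2+\delta)\dim G=n .$$
This space injects into $H^1(Y,\mathrm{ad}\,\rho_0)$ because $q_*$ is surjective. Its image in the cohomology of $\partial N$ is stable under conjugation. Hence Theorem 3.3 applies to a smooth Zariski neighbourhood $Z$ of $\rho_0$.

The surjectivity of $q_*$ also implies that
$$\operatorname{Hom}(\Gamma,G)/\!/G\longrightarrow\operatorname{Hom}(\pi_1(Y),G)/\!/G$$
is a closed immersion. So the image of $\operatorname{Hom}(\Gamma,G)$ in $\mathcal X$ is closed. By Theorem 3.3 (1), every very stable bundle on $\partial N$ is induced by a representation of $\Gamma$.

Applying $g\mapsto\bar g$ to the transition functions of $F$ gives a very stable holomorphic bundle $\bar F$ on $\widetilde X^-$. Choose $\rho$ inducing $E$ on $Y$ and $\bar F$ on $\widetilde X^-$. Then $\bar\rho$ induces $F$ on $\widetilde X$. ∎

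**Theorem 3.5.** *Assume that $C=\partial N$ is connected of genus $g\ge2$ and that $H_2(N,\mathbb Q)=0$. Then every point of $\mathcal U_C$ outside a thin subset is induced by a representation of $\pi_1(N)$.*

*Proof.* The manifold $N$ is homotopy equivalent to a two-dimensional complex of Euler characteristic $1-g$. So $\Gamma=\pi_1(N)$ has a presentation with $m$ generators and $m-g$ relations, and $H_1(N,\mathbb Q)$ has dimension $g$. Since $H_1(N,C;\mathbb Q)\cong H^2(N,\mathbb Q)=0$, there are $w_1,\dots,w_g\in\pi_1(C)$ which give a basis of $H_1(N,\mathbb Q)$.

The relations, together with words representing the $w_i$, define a map $K^m\to K^m$ whose matrix of exponent sums is nonsingular. By the theorem of Gerstenhaber and Rothaus [GR], such a map has nonzero degree and is therefore surjective. It follows that
$$\operatorname{Hom}(\Gamma,K)\longrightarrow K^g,\qquad\rho\longmapsto(\rho(w_1),\dots,\rho(w_g))$$
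is surjective. Being semialgebraic, it has a real analytic semialgebraic section over a nonempty connected open set. Let $\Sigma$ be the image of this section.

Since $K^m$ is a real form of $G^m$, the Zariski closure of $\Sigma$ in $\operatorname{Hom}(\Gamma,G)$ has complex dimension $\dim_{\mathbb R}\Sigma$. Let $Z$ be its smooth locus. The $g$-tuples generating a dense subgroup are dense in $K^g$, so there is a good $\rho_0\in\Sigma\cap Z$. At this point,
$$T_{\rho_0}Z=T_{\rho_0}\Sigma\otimes\mathbb C .$$
Thus the image $W$ of $T_{\rho_0}Z$ in $H^1(C,\mathrm{ad}\,\rho_0)$ is stable under conjugation. It maps onto the first cohomology of the free group on $w_1,\dots,w_g$ with coefficients in $\mathrm{ad}\,\rho_0$, which has dimension $(g-1)\dim G=n$. The result follows from Theorem 3.3 (2). ∎
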